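\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,fullpage,amsmath,amssymb,amsthm,enumitem,framed}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{alg}{Algorithm}
\newenvironment{Algorithm}{\begin{framed}\begin{alg}}{\end{alg}\end{framed}}
\setlist{itemsep=1pt,topsep=3pt}

\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\gain}{\mathrm{gain}}
\newcommand{\loss}{\mathrm{loss}}
\newcommand{\lp}{\mathrm{lp}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\sym}{\mathbin{\triangle}}
\newcommand{\one}{\mathbf 1}

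\title{Fully Dynamic Deterministic Correlation Clustering\\ in Constant Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider correlation clustering on a complete graph whose $(+)$ and $(-)$ labels are flipped one at a time by an adversary. For every fixed $\eps>0$, we give a \emph{deterministic} algorithm that maintains a $(1.3865+\eps)$-approximation with \emph{constant worst-case} update time. The best previous dynamic algorithm is randomized, has ratio $1.485$, and needs $O(\log n)$ update time to be correct with high probability. No deterministic $O(1)$-approximation with polylogarithmic update time was known. We also obtain the same ratio for the static problem in deterministic linear time. The constant $1.3865$ comes from a recent rounding inequality of Garc\'ia-Soriano and Schohn. Our main new tool is a deterministic linear-time procedure that selects a small vertex sample preserving the codegrees of a graph.
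\end{abstract}

\section{Introduction}
In correlation clustering \cite{BBC04}, every pair among $n$ vertices is labeled $(+)$ or $(-)$. We seek a partition of the vertices with as few \emph{disagreements} as possible, where a disagreement is a $(+)$ pair that is separated or a $(-)$ pair that is kept together. The best known polynomial-time approximation ratio is $1.3865+\eps$ \cite{GS26}.

When labels change over time, we would like to keep a good clustering without recomputing it. Dynamic versions of the pivot algorithm \cite{ACN08} achieve ratios close to $3$ with polylogarithmic or constant update time \cite{BDHSS19,DMM24,BCCGM24}. They assume that the updates are fixed in advance.

Braverman, Dharangutte, Pai, Shah, and Wang \cite{BDPSW25} allowed an \emph{adaptive} adversary, who sees the clustering before choosing each flip. They maintain an $O(1)$-approximation with high probability in $O(\log^2 n)$ amortized time. Cao et al.\ \cite{CCL+26} improved this to ratio $1.485$ and worst-case time $O(\log(1/\delta))$, where $\delta$ is the probability of failing at any one prescribed update.

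Both algorithms are Monte Carlo, and the obstacle to removing the randomness is already present in the static problem. According to \cite{CCL+26}, the fastest known deterministic $O(1)$-approximation takes $O(nm)$ time on instances with $m$ positive pairs. Efficient deterministic algorithms, dynamic or static, are posed as an open problem in \cite{BDPSW25}, and \cite{CCL+26} discuss what a linear-time one would imply. This leads to the following question.
\begin{quote}
\centering\itshape Can a deterministic algorithm with constant update time match the best approximation ratio known for static correlation clustering?
\end{quote}

\subsection{Our contribution}
We show that it can. We work in the following model.

\begin{definition}[Dynamic label flips]
The vertex set $V$ is fixed, and initially all pairs are labeled $(-)$. An update names a pair, whose label is then flipped. The algorithm runs on a word RAM with $\Theta(\log n)$-bit words and may use $O(n)$ time for initialization. Between updates it must report the cluster of a given vertex in $O(1)$ time, and list a given cluster in time linear in its size.
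\end{definition}

\begin{theorem}\label{thm:main}
For every fixed $\eps>0$, there is a deterministic algorithm that, after every update of an arbitrary sequence of label flips, holds a $(1.3865+\eps)$-approximate correlation clustering. Its worst-case update time is $O_\eps(1)$.
\end{theorem}

The guarantee holds for sequences of any length, and against an adversary who sees the entire memory of the algorithm. The static consequence also appears to be new, even with $1.3865$ replaced by an arbitrary constant.

\begin{theorem}\label{thm:static}
For every fixed $\eps>0$, there is a deterministic $(1.3865+\eps)$-approximation algorithm for correlation clustering that runs in $O_\eps(n+m)$ time, given the list of the $m$ positive pairs.
\end{theorem}

The only external result used in the proofs is Proposition~\ref{prop:GS}, which supplies the number $1.3865$. Without it, the paper is a complete proof of both theorems with ratio $2+\eps$. The hidden constants are towers of exponentials of bounded height in $1/\eps$, so we make no claim of practicality and report no experiments.

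\paragraph{Comparison with \cite{BDPSW25} and \cite{CCL+26}.} For algorithms that are correct throughout a polynomially long sequence of adaptive updates, the bounds are as follows.
\begin{center}
\begin{tabular}{llll}
 & Ratio & Update time & Guarantee\\\hline
\cite{BDPSW25} & large constant & $O(\log^2 n)$ amortized & with high probability\\
\cite{CCL+26} & $1.485$ & $O(\log n)$ worst case & with high probability\\
Theorem~\ref{thm:main} & $1.3865+\eps$ & $O(1)$ worst case & deterministic
\end{tabular}
\end{center}
With constant update time, the algorithm of \cite{CCL+26} has a constant failure probability at each update. We use their framework of storing a clustering together with its disagreements and rebuilding it periodically. What we add is a deterministic rebuilding algorithm whose time is linear in the number of disagreements.

\paragraph{Comparison with \cite{GS26}.} Garc\'ia-Soriano and Schohn obtain ratio $1.3865+\eps$ for the static problem, either deterministically in polynomial time or with randomization in $\widetilde O(n)$ time. We do not improve their ratio. They confine the search for a cluster to a small set grown by thresholding from a neighborhood, and they optimize there using weak regularity. They also remark that rounding can be done by repeatedly finding a set that pays for itself. We use both ideas. Their search starts from every vertex, which is too slow for us. We show how to choose a few starting vertices deterministically.

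\subsection{Technical overview}
Suppose first that the graph of $(+)$ pairs has degrees at most $\Delta$, and that we accept an additive error $\delta n\Delta$. Only clusters of size $\Omega(\Delta)$ then matter. Exploring the surroundings of a vertex costs about $\Delta^2$, so in time $O(n\Delta)$ we can explore only $O(n/\Delta)$ vertices. Random vertices would do. A deterministic choice could consist entirely of vertices that are useless for finding clusters.

We ask for a sample whose weighted codegrees approximate the true codegrees in $\ell_2$, and build it by repeated halving, as in discrepancy theory \cite{CM96}. A greedy halving step appears to need the codegrees themselves, which we cannot afford to compute. To avoid this, we cut every \emph{sorted} adjacency list into blocks of length $L$ and balance only the intersections of blocks. This takes $O(L)$ time per edge. Since all lists are sorted in the same order, the intersection of two lists splits into only $O(\Delta/L)$ block intersections, and Cauchy--Schwarz bounds the error. As the sample shrinks we can afford longer blocks. Both the errors and the running times then form convergent series.

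From the sample we grow $O(n/\Delta)$ \emph{bags} of size $O(\Delta)$. Outside a small exceptional set, \emph{every} set of at most $\Delta$ vertices can be cheaply split into singletons and subsets of bags. Optimizing inside a bag is a dense problem that takes $O(\Delta^2)$ time. This lets us solve the cluster LP with a constant number of price updates, and then round it greedily. A shifting argument removes the degree assumption.

Finally, given a clustering with $k$ disagreements, we reduce the task of improving it to an ordinary instance with $O(k)$ positive pairs. The result stays good for $\Omega(\eps k)$ updates, which pay for the next rebuild.

\subsection{Additional Works on Correlation Clustering}
The cluster LP and the budget analysis of its rounding are due to Cao et al.\ \cite{CCL+24}. It was solved in sublinear randomized time by multiplicative weights in \cite{CCL+25}. Deterministic pivoting against budgets goes back to van Zuylen and Williamson \cite{vZW09}, and \cite{FKKT25} give a deterministic $(3+\eps)$-approximation in $\widetilde O(n^3)$ time. Our treatment of nearly perfect clusters follows the preclustering of \cite{CLLN23,CCL+24}. Vertex updates, which we do not consider, are studied in \cite{CLMP24,BDF+26}.

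\paragraph{Open problems.} It would be useful to have a deterministic algorithm whose constants are small enough for practice. We also do not know whether constant update time can achieve the integrality gap of the cluster LP, which lies in $[4/3,1.3865]$ \cite{CCL+24,GS26}.

\section{Preliminaries}
\paragraph{Notation.} We identify an instance with its graph $G=(V,E)$ of $(+)$ pairs. We write $N(v)$ for the neighborhood of $v$ and $N[v]=N(v)\cup\{v\}$. The numbers of edges and non-edges inside $S$ are $e(S)$ and $\bar e(S)$, and $e(S,S')$ counts edges between disjoint sets. For a function $g$ on vertices, $g(S)=\sum_{v\in S}g(v)$. Define
\[
\gain(S)=e(S)-\bar e(S),\qquad \gain(\cC)=\sum_{S\in\cC}\gain(S),\qquad \cost(\cC)=|E|-\gain(\cC).
\]
For a clustering $\cC$, $\cost(\cC)$ is the number of disagreements, and $\OPT(G)$ is its minimum. Splitting a cluster $S$ of an optimal clustering cannot help, so
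\begin{equation}\label{eq:half}
e(X,S\setminus X)\ge \tfrac12|X|\,|S\setminus X|\quad\text{for all }X\subseteq S.
\end{equation}
In particular, $|S|-1\le 2\deg(v)$ for all $v\in S$, and $\gain(S)\ge0$.

The accuracy parameters $\eps,\delta,\gamma,\eta,\xi$ are reciprocals of positive integers. We never use hashing. To compare lists of pairs, we rename the vertices occurring in them as $1,2,\dots$ using a scratch array, and then radix sort. This takes time linear in the length of the lists. Scratch arrays are cleaned after each use.

\paragraph{The cluster LP.} A \emph{fractional clustering} assigns weights $z_S\ge0$ to nonempty sets $S\subseteq V$ so that $\sum_{S\ni v}z_S=1$ for all $v$. With $y_{uv}=\sum_{S\supseteq\{u,v\}}z_S$, its value is
\[
\lp(z)=\sum_{uv\in E}(1-y_{uv})+\sum_{uv\notin E}y_{uv}=|E|-\sum_S z_S\,\gain(S).
\]
A \emph{budget} is a pair of functions $b^+,b^-:[0,1]\to\mathbb R_{\ge0}$. It gives a pair $uv$ the amount $b(uv)=b^+(y_{uv})$ if $uv\in E$, and $b(uv)=b^-(y_{uv})$ otherwise. For $C\subseteq U\subseteq V$, the \emph{surplus} from making $C$ a cluster when $U$ is the set of unclustered vertices is
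\[
\varphi_U(C)=\sum_{uv\subseteq U,\ uv\cap C\neq\emptyset}b(uv)\;-\;e(C,U\setminus C)-\bar e(C).
\]

\begin{definition}[cf.\ \cite{CCL+24,GS26}]\label{def:cert}
A budget is \emph{sufficient} if, for every graph, every fractional clustering and every nonempty $U\subseteq V$, some nonempty $C\subseteq U$ has $\varphi_U(C)\ge0$. A ratio $\alpha\in[1,2]$ is \emph{certified} if there are finitely many sufficient budgets $b_i$, and weights $\lambda_i>0$ with sum $1$, such that for all $y\in[0,1]$,
\[
\sum_i\lambda_ib_i^+(y)\le\alpha(1-y)\qquad\text{and}\qquad\sum_i\lambda_ib_i^-(y)\le\alpha y .
\]
\end{definition}
These inequalities force each $b_i$ to be bounded and to satisfy $b_i^-(0)=0$.

The ratio $2$ is certified by the single budget $b^+(y)=\frac{2(1-y)}{2-y}$, $b^-(y)=\frac{y}{2-y}$ of cluster-based rounding \cite{CCL+24}. Indeed, choose a set $S$ meeting $U$ with probability proportional to $z_S$, and let $C=S\cap U$. The sets that meet, split, and contain a pair $uv\subseteq U$ have total weights $2-y_{uv}$, $2(1-y_{uv})$, and $y_{uv}$, respectively. So the expected surplus is zero.

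\begin{proposition}[{\cite{GS26}}]\label{prop:GS}
The ratio $1.3865$ is certified.
\end{proposition}
This is what the analysis of the rounding theorem of \cite{GS26} establishes, with two budgets: the one above, and that of their conditional-affine pivot rule. Sufficiency of both is stated explicitly in their remark ``Rounding by dual separation'' in Section~3.2. Their proof includes a verification of polynomial inequalities in exact arithmetic.

\section{Our Main Algorithm}
Fix a certified ratio $\alpha$ and its budgets. We prove Theorems~\ref{thm:main} and~\ref{thm:static} with $\alpha$ in place of $1.3865$. Section~\ref{sec:sub} constructs the sample and the bags. Section~\ref{sec:static} uses them in a static algorithm with additive error. Section~\ref{sec:main} gives the rebuilding step and the dynamic algorithm, which is analyzed in Section~\ref{sec:analysis}. All algorithms are deterministic.

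\subsection{Technical Subroutines}\label{sec:sub}
In this subsection, $G$ has $n$ ordered vertices and degrees at most $\Delta$, where $\Delta\ge1$. For $P\subseteq V$, let $c_P(v,w)=|N(v)\cap N(w)\cap P|$. We allow $v=w$.

\paragraph{An algorithm that samples vertices.} We begin with one halving step.

\begin{Algorithm}\label{alg:halve}
\textbf{Halving a sample.}\\
\textbf{Input:} Positive integers $W,\kappa$ with $4\kappa^3W\le\Delta$, and $P\subseteq V$ with $|P|\le n/W$.
\begin{enumerate}
\item For each $v$, list $L_v=N(v)\cap P$ in increasing order. Let $Z_1=\{v:|L_v|>\kappa\Delta/W\}$.
\item For each $v\notin Z_1$, cut $L_v$ into consecutive \emph{blocks} of length $4\kappa^4$, the last possibly shorter. We say $v$ \emph{owns} these blocks; blocks with different owners are regarded as distinct. Let $a(p,q)$ be the number of blocks containing both $p$ and $q$.
\item For $p\in P$ in increasing order, choose $\sigma(p)\in\{-1,1\}$ with $\sigma(p)\sum_{q<p}\sigma(q)a(p,q)^2\le0$.
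\item For $v\notin Z_1$, compute $\Phi_v=\sum_{I\text{ owned by }v}\sum_{p,q\in I}\sigma(p)\sigma(q)a(p,q)$.\\ Let $Z_2=\{v\notin Z_1:\Phi_v>\kappa\Delta^2/W\}$.
\item Return the smaller sign class $P'\subseteq P$ and the set $Z=Z_1\cup Z_2$.
\end{enumerate}
\end{Algorithm}

\begin{lemma}\label{lem:halve}
Algorithm~\ref{alg:halve} takes $O(n+\kappa^4n\Delta/W)$ time. It satisfies $|P'|\le|P|/2$, $|Z|\le2n/\kappa$, and
\[
\sum_{w\notin Z}\bigl(Wc_P(v,w)-2Wc_{P'}(v,w)\bigr)^2\le\Delta^3/\kappa^2\qquad\text{for every }v\notin Z.
\]
\end{lemma}
\begin{proof}
Scanning $P$ in order produces the sorted lists in $O(n+|P|\Delta)$ time. Each $p$ lies in at most $\Delta$ blocks. Scanning these blocks gives all nonzero values $a(p,\cdot)$ in $O(\kappa^4\Delta)$ time, and hence gives $\sigma(p)$. In a second pass we recompute $a(p,\cdot)$ and scan the same blocks to add the terms involving $p$ to the sums $\Phi_v$. This proves the time bound.

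Since $\sum_v|L_v|\le n\Delta/W$, we have $|Z_1|\le n/\kappa$. Expanding the squares shows that
\[
\Phi_v=\sum_{I\text{ owned by }v}\ \sum_{\text{all blocks }J}\sigma(I\cap J)^2\ge0 .
\]
By the choice of signs,
\[
\sum_{v\notin Z_1}\Phi_v=\sum_{p,q\in P}\sigma(p)\sigma(q)a(p,q)^2\le\sum_{p\in P}a(p,p)^2\le n\Delta^2/W .
\]
Hence $|Z_2|\le n/\kappa$.

Let $v,w\notin Z$. Each owns at most $\Delta/(4\kappa^3W)+1\le\Delta/(2\kappa^3W)$ blocks. As we traverse $L_v\cap L_w$ in increasing order, neither the current block of $v$ nor that of $w$ moves backwards. So at most $\Delta/(\kappa^3W)$ pairs $(I,J)$, with $I$ owned by $v$ and $J$ by $w$, have a nonempty intersection. These intersections partition $L_v\cap L_w$. By Cauchy--Schwarz,
\[
\sum_{w\notin Z}\sigma(L_v\cap L_w)^2\le\frac{\Delta}{\kappa^3W}\,\Phi_v\le\frac{\Delta^3}{\kappa^2W^2}.
\]
Finally, $c_P(v,w)-2c_{P'}(v,w)=\pm\sigma(L_v\cap L_w)$.
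\end{proof}

Iterating gives the error that random sampling achieves for approximate matrix multiplication \cite{DKM06}, outside a small exceptional set.

\begin{lemma}[Sampling]\label{lem:sample}
For every integer $r\ge1$, in $O(r^4n\Delta)$ time we can compute an integer $W\ge\Delta/(2^{23}r^3)$ and sets $P,Z\subseteq V$ such that $|P|\le n/W$, $|Z|\le n/r$, and
\[
\sum_{w\notin Z}\bigl(c_V(v,w)-Wc_P(v,w)\bigr)^2\le\Delta^3/r^2\qquad\text{for every }v\notin Z.
\]
\end{lemma}
\begin{proof}
Let $t\ge0$ be the largest integer with $2^{22+t}r^3\le\Delta$, or $t=0$ if there is none. Start from $P_0=V$. For $i=0,\dots,t-1$, obtain $P_{i+1}$ from $P_i$ by Algorithm~\ref{alg:halve} with weight $2^i$ and
\[
\kappa_i=8r\cdot\min\{i+1,\,t-i\}^2 .
\]
The input condition holds: with $j=t-i$, the inequality $j^6\le2^{11+j}$ gives $4\kappa_i^32^i\le2^{11}r^3j^62^{t-j}\le\Delta$.

Return $W=2^t$, $P=P_t$, and the union $Z$ of the exceptional sets. Since $\sum_i1/\kappa_i\le\frac{2}{8r}\cdot\frac{\pi^2}{6}\le\frac1{2r}$, we have $|Z|\le n/r$. The error bound follows from the triangle inequality in $\ell_2(V\setminus Z)$. The time is $\sum_{i<t}O(n+r^4(i+1)^8n\Delta/2^i)=O(r^4n\Delta)$.
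\end{proof}

\paragraph{An algorithm for dense quadratic optimization.} The next lemma also follows from algorithmic weak regularity \cite{FK99,FLZ19}. We derive it from Lemma~\ref{lem:sample}.

\begin{lemma}\label{lem:dense}
Let $|B|\le s$. For $S\subseteq B$, let $f(S)=\sum_{v\in S}a_v+\sum_{uv\subseteq S}M_{uv}$, where the coefficients are integers with $|a_v|\le\kappa s$ and $|M_{uv}|\le\kappa$, for an integer $\kappa\ge1$. In $O_{\kappa,\gamma}(s^2)$ time we can find $S$ with $f(S)\ge\max f-\gamma s^2$.
\end{lemma}
\begin{proof}
For each integer $j\in[-\kappa,\kappa]$, let $H_j$ be the graph on $B$ of pairs with $M_{uv}=j$. Apply Lemma~\ref{lem:sample} to $H_j$ with degree bound $s$ and a large constant $r$. This gives $P_j$ of size $O(r^3)$ and a set $Z_j$. Let $Z=\bigcup_jZ_j$. The \emph{type} of $v\in B\setminus Z$ consists of $\lfloor ra_v/s\rfloor$ and the sets $N_{H_j}(v)\cap P_j$ for all $j$. There are $\rho=O_{\kappa,r}(1)$ possible types.

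Suppose $S,S'\subseteq B\setminus Z$ contain equally many vertices of each type, and put $x=\one_S-\one_{S'}$. Let $A$ be the adjacency matrix of $H_j$. Then
\[
\sum_{v,w}x_vx_wc_{P_j}(v,w)=\sum_{p\in P_j}x(N_{H_j}(p))^2=0 .
\]
The error matrix of Lemma~\ref{lem:sample}, restricted to $B\setminus Z$, has Frobenius norm at most $s^2/r$. Therefore $\|Ax\|^2=\sum_{v,w}x_vx_wc_B(v,w)\le\|x\|^2s^2/r\le s^3/r$. The numbers of $H_j$-edges in $S$ and $S'$ differ by $\frac12|(\one_S+\one_{S'})^{\top}Ax|\le s^2/\sqrt r$. The linear terms of $f$ differ by at most $s^2/r$. Hence $|f(S)-f(S')|=O(\kappa^2s^2/\sqrt r)$.

Order the vertices of each type. Evaluate $f$ on every set that takes from each type a prefix whose length is a multiple of $\lceil s/(r\rho)\rceil$, and return the best. There are at most $(r\rho+1)^\rho$ candidates. A maximizer of $f$ has the same type counts as some candidate after we delete $Z$ and at most $s/r$ further vertices. Each deletion changes $f$ by at most $2\kappa s$. The total error is $O(\kappa^2s^2/\sqrt r)$, which is at most $\gamma s^2$ for large $r$.
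\end{proof}

\paragraph{An algorithm that builds bags.} We now grow a set around each sampled vertex, by thresholding as in \cite{GS26}.

\begin{lemma}[Bags]\label{lem:bags}
In $O_\delta(n\Delta)$ time we can compute a set $Z$ with $|Z|\le\delta n$, and a family $\cB$ of $O_\delta(n/\Delta)$ subsets of $V\setminus Z$, called bags, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Each bag has size $O_\delta(\Delta)$, and each vertex is in $O_\delta(1)$ bags.
\item Every $C\subseteq V\setminus Z$ with $|C|\le\Delta$ has a partition with at most $\delta\Delta|C|$ edges between different parts, in which each part either is a singleton, or lies in a bag and has size at least $\delta^3\Delta/8$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:sample} with $r=4/\delta^2$, obtaining $W$, $P$ and $Z_0$. Let $Z_1=\{v:W|N(v)\cap P|>4\Delta/\delta\}$. Both $Z_0$ and $Z_1$ have size at most $\delta n/4$. Put $R=16/\delta^4$. For $p\in P$ and $0\le i<R$, define
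\[
B_p^0=N(p),\qquad B_p^{i+1}=B_p^i\cup\{v:|N(v)\cap B_p^i|\ge\Delta/R\}.
\]
Counting edges gives $|B_p^{i+1}|\le(R+1)|B_p^i|$. So $B_p^R$ has size $O_\delta(\Delta)$ and is found in $O_\delta(\Delta^2)$ time. Since $|P|=O_\delta(n/\Delta)$, we have $\sum_p|B_p^R|\le Kn$ for a constant $K=K(\delta)$. Let $Z_2$ be the set of vertices in more than $2K/\delta$ of the sets $B_p^R$. Take $Z=Z_0\cup Z_1\cup Z_2$ and the bags $B_p^R\setminus Z$. This gives the bounds on $|Z|$ and the time, as well as (i).

For (ii), it suffices to find in each nonempty $C$ one admissible part $X$ with $e(X,C\setminus X)\le\delta\Delta|X|$, and then to continue with $C\setminus X$. If a vertex has at most $\delta\Delta$ neighbors in $C$, take it as a singleton. Otherwise fix any $v\in C$. Then
\[
\sum_{w\in C}c_V(v,w)=\sum_{u\in N(v)}|N(u)\cap C|\ge\delta^2\Delta^2 .
\]
By Cauchy--Schwarz, replacing $c_V$ with $Wc_P$ changes this sum by at most $\sqrt{|C|}\,\Delta^{3/2}/r\le\delta^2\Delta^2/4$. Thus $W\sum_{p\in N(v)\cap P}|N(p)\cap C|\ge\delta^2\Delta^2/2$. As $v\notin Z_1$, some $p\in P$ has $|N(p)\cap C|\ge\delta^3\Delta/8$.

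Let $X_i=C\cap B_p^i$. These sets are nested, so $|X_{i+1}\setminus X_i|\le\Delta/R$ for some $i<R$. Each vertex of $C\setminus X_{i+1}$ has fewer than $\Delta/R$ neighbors in $X_i$. Therefore
\[
e(X_i,C\setminus X_i)\le2\Delta^2/R=\delta\Delta\cdot\delta^3\Delta/8\le\delta\Delta|X_i|,
\]
and we take $X=X_i$.
\end{proof}

\subsection{A static algorithm with additive error}\label{sec:static}
In Lemmas~\ref{lem:lp} and~\ref{lem:round}, $\Delta$ is an integer with $2\deg(v)+1\le\Delta$ for all $v$. By \eqref{eq:half}, optimal clusters then have size at most $\Delta$.

\paragraph{An algorithm that solves the LP.} We put a price on each vertex and update the prices by online gradient descent \cite{Zin03}.

\begin{lemma}\label{lem:lp}
In $O_\delta(n\Delta)$ time we can compute an integer $T=O_\delta(1)$ and a multiset of sets of size $O_\delta(\Delta)$ that covers every vertex exactly $T$ times. Giving each member weight $1/T$ yields a fractional clustering $z$ with $\lp(z)\le\OPT(G)+4\delta n\Delta$.
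\end{lemma}
\begin{proof}
Compute the bags of Lemma~\ref{lem:bags}, and let $s=O_\delta(\Delta)$ with $s\ge\Delta$ bound their sizes. Replace each bag by $\lceil8s/(\delta^3\Delta)\rceil$ copies. Let the integer $\beta=O_\delta(1)$, $\beta\ge1$, bound the number of bags now containing any one vertex.

Let $g^*=|E|-\OPT(G)$. Take an optimal clustering, delete $Z$, split the clusters by Lemma~\ref{lem:bags}(ii), and discard singletons. Deleting a vertex from a set lowers its gain by at most $\Delta$, and splitting lowers it by at most the number of edges cut. There are enough copies to assign the remaining parts to distinct bags. So there exist disjoint, possibly empty, sets $X_B\subseteq B$ with
\[
\sum_B\gain(X_B)\ge g^*-2\delta n\Delta .
\]

Put $Q=\beta^2/\delta$ and $T=Q/\delta$. Start with prices $\pi^1(v)=0$. In round $t=1,\dots,T$, use Lemma~\ref{lem:dense} to choose in each bag $B$ a set $S_B^t$ that approximately maximizes $\gain(S)-\frac\Delta Q\pi^t(S)$; multiplying by $Q$ makes the coefficients integral. There are $O_\delta(n/\Delta)$ bags of size $O_\delta(\Delta)$, so a constant accuracy keeps the sum of the errors below $\delta n\Delta$. A round takes $O_\delta(n\Delta)$ time. Let $\ell_v^t$ be the number of sets chosen in round $t$ that contain $v$. Let $\pi^{t+1}(v)$ be the point of $[0,Q]$ closest to $\pi^t(v)+\ell_v^t-1$.

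Comparing $S_B^t$ with $X_B$, and using that the sets $X_B$ are disjoint, we get
\begin{equation}\label{eq:round}
\sum_B\gain(S_B^t)\ge g^*-3\delta n\Delta+\frac\Delta Q\sum_v\pi^t(v)(\ell_v^t-1).
\end{equation}
For every $x\in[0,Q]$,
\[
(\pi^{t+1}(v)-x)^2\le(\pi^t(v)-x)^2+2(\pi^t(v)-x)(\ell_v^t-1)+\beta^2 .
\]
Let $\ex_v=\max\{0,\sum_t\ell_v^t-T\}$. Sum the last inequality over $t$, with $x=Q$ if $\ex_v>0$ and $x=0$ otherwise. This gives
\[
\sum_t\pi^t(v)(\ell_v^t-1)\ge Q\,\ex_v-\tfrac12(Q^2+T\beta^2)=Q\,\ex_v-\delta QT .
\]
By \eqref{eq:round}, the total gain of all chosen sets is at least $T(g^*-4\delta n\Delta)+\Delta\sum_v\ex_v$. Remove each $v$ from $\ex_v$ of the sets containing it, which loses at most $\Delta\sum_v\ex_v$. Discard empty sets, and add singletons until every vertex is covered exactly $T$ times.
\end{proof}

\paragraph{An algorithm that rounds the LP.} Sufficiency says that some set pays for itself. With a little slack, such a set can be found inside a bag. The algorithm therefore needs only the budgets, and never runs the rounding scheme that they came from.

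\begin{lemma}\label{lem:round}
Let $b$ be one of the fixed budgets, and let $z$ be given by Lemma~\ref{lem:lp}. In $O_\delta(n\Delta)$ time we can compute a clustering of cost at most $\sum_{uv}b(uv)+\delta n\Delta$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be the graph of pairs that are edges or have $y_{uv}>0$. Its degrees are at most some $\Delta_1=O_\delta(\Delta)$. Scanning the $T$ sets containing each vertex gives $\Gamma$ and $y$ in $O_\delta(n\Delta)$ time. Since $b^-(0)=0$, the budget vanishes outside $\Gamma$.

Only the values of $b^\pm$ at multiples of $1/T$ are used. Round them up to multiples of $1/Q$, for a constant $Q\ge2\Delta_1/(\delta\Delta)$. The resulting finite table is part of the algorithm. Rounding up lowers no surplus and raises the total budget by at most $\delta n\Delta/2$. From now on $b$ denotes the rounded budget, and $\kappa\ge1$ is an integer bound on its values.

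Set $\Lambda=1+\Delta+2\kappa\Delta_1$. Choose a constant $\gamma$ with $4\gamma\Lambda\le\delta\Delta/2$. Apply Lemma~\ref{lem:bags} to $G$ with degree bound $\Lambda$ and accuracy $\gamma$, obtaining new $Z$ and $\cB$. Let
\[
h(uv)=b(uv)-\one[uv\in E],\qquad h_U(v)=\sum_{w\in U\setminus\{v\}}h(vw).
\]
Then $h$ vanishes outside $\Gamma$, and $\sum_w|h(vw)|\le\Lambda$ for every $v$. Moreover,
\begin{equation}\label{eq:surplus}
\varphi_U(X)=\sum_{v\in X}h_U(v)+\sum_{uv\subseteq X}M_{uv},\qquad
M_{uv}=\begin{cases}2-b(uv)&uv\in E,\\-1-b(uv)&uv\notin E.\end{cases}
\end{equation}
Define $\psi_U(X)=\varphi_U(X)+3\gamma\Lambda|X|$ and $\tau=\gamma^4\Lambda^2/24$.

\begin{claim}\label{clm:exists}
If $\emptyset\ne U\subseteq V\setminus Z$, then either $\psi_U(\{v\})\ge0$ for some $v\in U$, or $\psi_U(X)\ge3\tau$ for some $B\in\cB$ and $X\subseteq B\cap U$.
\end{claim}
\begin{proof}
By sufficiency, some nonempty $C\subseteq U$ has $\varphi_U(C)\ge0$. Then $\frac12|C|(|C|-1-\Delta)\le\bar e(C)\le\kappa\Delta_1|C|$, so $|C|\le\Lambda$. Partition $C$ by Lemma~\ref{lem:bags}(ii). Since $M_{uv}\le2$ on edges and $M_{uv}<0$ on non-edges, \eqref{eq:surplus} shows that the values $\varphi_U(X)$ of the parts sum to at least $-2\gamma\Lambda|C|$. So some part has $\psi_U(X)\ge\gamma\Lambda|X|$. It is either a singleton, or a subset of a bag with $|X|\ge\gamma^3\Lambda/8$.
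\end{proof}

\begin{Algorithm}\label{alg:round}
\textbf{Greedy rounding.}\\
Make the vertices of $Z$ singletons, set $U=V\setminus Z$, and mark all bags \emph{active}. To \emph{emit} $X$ means to make it a cluster and remove it from $U$. Repeat while one of the following applies.
\begin{enumerate}
\item If some $v\in U$ has $\psi_U(\{v\})\ge0$, emit $\{v\}$.
\item Otherwise, if some bag $B$ is active, \emph{examine} it: use Lemma~\ref{lem:dense} to find $X\subseteq B\cap U$ maximizing $\psi_U$ up to error $\tau$. If $\psi_U(X)\ge\tau$, emit $X$. If not, mark $B$ inactive and set its counter to $0$.
\end{enumerate}
Whenever $h_U(v)$ changes for some $v\in U$, add the absolute value of the change to the counter of every bag containing $v$. An inactive bag becomes active when its counter reaches $\tau$.
\end{Algorithm}

Lemma~\ref{lem:dense} applies after multiplying $\psi_U$ by $Q/\gamma$. When a bag $B$ becomes inactive, all subsets of $B\cap U$ have $\psi_U<2\tau$. By \eqref{eq:surplus}, they have $\psi_U<3\tau$ for as long as $B$ stays inactive. Claim~\ref{clm:exists} therefore shows that $U=\emptyset$ when the algorithm stops.

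The surpluses of the emitted sets sum to the total budget of $G-Z$ minus the cost incurred on $G-Z$. Each emitted set has $\varphi_U(X)\ge-3\gamma\Lambda|X|$, and at most $\gamma\Lambda n$ edges meet $Z$. So the cost exceeds the rounded budget by at most $4\gamma\Lambda n\le\delta n\Delta/2$.

It remains to bound the time. Removing a vertex changes $h_U$ only at its $\Gamma$-neighbors, each of which is in $O_\delta(1)$ bags. So the values $h_U$, the counters, and the lists of eligible vertices and active bags are maintained in $O_\delta(n\Delta)$ total time. An examination takes $O_\delta(\Delta^2)$ time. By \eqref{eq:surplus}, $\psi_U(X)\le5\Lambda|X|$. Thus a successful examination removes at least $\tau/(5\Lambda)=\Omega_\delta(\Delta)$ vertices, and there are $O_\delta(n/\Delta)$ of these. The counter of $B$ receives at most $\Lambda|B|$ in total, so $B$ has at most $1+\Lambda|B|/\tau=O_\delta(1)$ unsuccessful examinations. There are $O_\delta(n/\Delta)$ bags, which completes the proof.
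\end{proof}

\paragraph{Arbitrary degrees.} We separate the degree scales by shifting, in the manner of \cite{Bak94}.

\begin{lemma}\label{lem:additive}
For any graph with $n$ vertices and $m$ edges, in $O_\eps(n+m)$ time we can compute a clustering of cost at most $\alpha\,\OPT(G)+\eps m$.
\end{lemma}
\begin{proof}
First suppose we have a degree bound $\Delta$ as above. Run Lemma~\ref{lem:lp}, apply Lemma~\ref{lem:round} for each budget $b_i$, and keep the cheapest result. Averaging with the weights $\lambda_i$ bounds its cost by
\begin{equation}\label{eq:bounded}
\alpha\,\lp(z)+\delta n\Delta\le\alpha\,\OPT(G)+9\delta n\Delta .
\end{equation}

In general, make isolated vertices singletons and put $q=20/\eps$. The \emph{level} of any other vertex is $\lfloor\log_q\deg(v)\rfloor$. For each shift $i\in\{0,\dots,q-1\}$, let $V_j$ contain the vertices with $\lfloor(\text{level}+i)/q\rfloor=j$. Cluster each $G[V_j]$ separately by \eqref{eq:bounded}, with $\Delta_j=1+2\max_{v\in V_j}\deg_G(v)$. Return the best clustering over all shifts. Degrees within $V_j$ differ by a factor of at most $q^q$, so $\sum_j|V_j|\Delta_j\le6q^qm$. The time is therefore linear.

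Consider the edges inside the clusters of an optimal clustering. Suppose such an edge $uv$ lies in a cluster $S$ and the level of $v$ exceeds that of $u$ by at least two. Then $|S|-1\le2\deg(u)<2\deg(v)/q$. Charging each such edge to $v$ shows that there are at most $4m/q$ of them. An edge whose levels differ by one is cut by exactly one shift. So for some shift, intersecting the optimal clusters with the sets $V_j$ raises the cost by at most $5m/q$. For this shift, the number of edges between different sets $V_j$ plus $\sum_j\OPT(G[V_j])$ is at most $\OPT(G)+5m/q$. Our cost is then at most
\[
\alpha\,\OPT(G)+10m/q+54\delta q^qm .
\]
Take $\delta=\eps/(108q^q)$.
\end{proof}

\subsection{The main algorithm}\label{sec:main}
As in \cite{CCL+26}, we represent the graph by a clustering $\cC$ and the list $D$ of its disagreements. The clustering is stored with a label for each vertex, a size and a doubly linked member list for each cluster, and a pool of unused labels. A vertex can be moved in $O(1)$ time. We must improve $\cC$ in time $O(|D|)$, which may be far less than $n$ or $m$.

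\paragraph{An auxiliary problem.} Large, nearly perfect clusters will be replaced by rewards for the vertices that could join them. Consider a graph on a vertex set $F$ with integer rewards $g(v)\ge0$. A \emph{plan} consists of a set $Y\subseteq F$ of vertices that take their reward, and a clustering $\cP$ of $F\setminus Y$. With $m_0=e(F)+g(F)$, define
\[
\loss(Y,\cP)=m_0-g(Y)-\gain(\cP)=e(F)-\gain(\cP)+g(F\setminus Y)\ge0 .
\]
Let $\loss^*$ be the minimum loss.

\begin{lemma}\label{lem:plan}
In $O_\eps(|F|+m_0)$ time we can compute a plan with loss at most $\alpha\,\loss^*+\eps m_0$.
\end{lemma}
\begin{proof}
A cluster $S$ of an optimal plan has nonnegative gain, so $\binom{|S|}2\le2m_0$ and $|S|-1\le2\sqrt{m_0}$. Hence every vertex with $g(v)>2\sqrt{m_0}$ is in $Y$ in every optimal plan. Put these vertices in $Y$ and delete them. This subtracts the same nonnegative number from the loss of every plan that has them in $Y$. So we may assume $g\le2\sqrt{m_0}$, with $m_0$ now an upper bound on $e(F)+g(F)$.

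Fix $\xi\le1/4$. Sort the vertices of positive reward in nonincreasing order by counting sort. Cut this list into groups $T_1,T_2,\dots$ as follows. A group whose first reward is $s_i$ takes $\lceil\xi s_i\rceil$ vertices, or all that remain. Let $q_i$ be its last reward. Put $g'(v)=q_i$ for $v\in T_i$, and $g'(v)=0$ if $g(v)=0$. Since $q_i\ge s_{i+1}$,
\[
\sum_i(|T_i|-1)(s_i-q_i)\le\xi s_1^2\le4\xi m_0 .
\]
The left side bounds both $g(F)-g'(F)$ and $\sum_i|T_i|s_i-g(F)$. Consequently $\sum_i|T_i|s_i\le2m_0$, and
\begin{equation}\label{eq:groups}
g(F)-g'(F)\le4\xi m_0,\qquad\sum_i\binom{|T_i|}2\le\xi m_0,\qquad\sum_iq_i^2\le\frac{2m_0}\xi+4m_0 .
\end{equation}
In the third bound, the term $4m_0$ accounts for the last group.

Form a graph $H$ by adding, for each $i$, a clique $Q_i$ on $q_i$ new vertices that is completely joined to $T_i$. With $K_0=\sum_i\binom{q_i}2$, it has $e(F)+g'(F)+K_0=O(m_0/\xi)$ edges. Given a plan, take the clusters $Q_i\cup(Y\cap T_i)$, the clusters of $\cP$, and singletons for the rest. By \eqref{eq:groups}, their gain is at least $K_0+g'(Y)+\gain(\cP)-\xi m_0$. Since $g'\le g$, this shows that $\OPT(H)\le\loss^*+\xi m_0$.

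Conversely, take any clustering $\mathcal O$ of $H$. For $O\in\mathcal O$, write $O_F=O\cap F$. Call $O$ \emph{captured} if $|O\cap T_i|>|O_F|/2$ for some $i$, which is then unique. Let $Y$ be the union of the sets $O_F$ of captured clusters, and let $\cP$ consist of the other nonempty sets $O_F$. For every $O$,
\[
\gain(O)\le\gain(O_F)+\sum_i\binom{|O\cap Q_i|}2+\sum_i|O\cap Q_i|\,\bigl(2|O\cap T_i|-|O_F|\bigr).
\]
If $O$ is not captured, the last sum is nonpositive. If it is captured, with $t=|O\cap T_i|$, the last sum is at most $q_it\le g'(O_F)$, and $\gain(O_F)\le\binom{2t-1}2\le4\binom t2$. Summing over $O$ gives
\[
\gain(\mathcal O)\le\gain(\cP)+K_0+g'(Y)+4\xi m_0 .
\]
With \eqref{eq:groups}, this yields $\loss(Y,\cP)\le\cost(\mathcal O)+8\xi m_0$.

Obtain $\mathcal O$ from Lemma~\ref{lem:additive} with accuracy $\xi^2$. The plan is then found in linear time, and its loss is at most $\alpha\,\loss^*+O(\xi m_0)$. Take $\xi$ to be a sufficiently small multiple of $\eps$.
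\end{proof}

\paragraph{An algorithm that improves a clustering.} Let $d(v)$ be the number of pairs of $D$ containing $v$. A cluster $K\in\cC$ with $d(K)=0$ is a clique component. We leave such clusters untouched and delete them from consideration, which does not change $\OPT$. All other clusters are found by scanning $D$.

\begin{Algorithm}\label{alg:improve}
\textbf{Improving a clustering.}\\
\textbf{Input:} $(\cC,D)$ with $k=|D|\ge1$, and $\eta\le1/1000$.
\begin{enumerate}
\item Call $K\in\cC$ \emph{solid} if $d(K)\le\eta|K|^2$. Its \emph{core} is $A=\{v\in K:d(v)\le|K|/20\}$. Let $F$ be the set of vertices in no core.
\item For $v\in F$, let $g(v)$ be the maximum of $0$ and the values $2|N(v)\cap A|-|A|$ over all cores $A$.
\item Compute a plan $(Y,\cP)$ for $G[F]$ and $g$ by Lemma~\ref{lem:plan}, with accuracy $\eta^2$.
\item Form $\cC'$ from the cores and the clusters of $\cP$. Each $v\in Y$ joins a core attaining $g(v)$ if $g(v)>0$, and becomes a singleton otherwise. Compute the disagreements $D'$ of $\cC'$.
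\end{enumerate}
\end{Algorithm}

\begin{lemma}\label{lem:improve}
Algorithm~\ref{alg:improve} gives $|D'|\le\alpha\,\OPT(G)+6002\eta k$. It can be run in $O_\eta(k)$ time, modifying $\cC$ in place.
\end{lemma}
\begin{proof}
Let $A$ be the core of a solid cluster $K$. Then $|K\setminus A|\le20d(K)/|K|\le|K|/50$. As $|N[v]\sym K|=d(v)$, we obtain
\begin{equation}\label{eq:core}
|N[v]\sym A|\le|A|/10\quad\text{for }v\in A,\qquad e(A,V\setminus A)\le|A|\,|K\setminus A|+d(K)\le21d(K).
\end{equation}
If $R$ is disjoint from $A$ and $e(A,R)\ge|A||R|/2$, it follows that $|R|\le43d(K)/|K|$. Hence
\begin{equation}\label{eq:joiners}
|\gain(R)|\le\binom{|R|}2\le1000\,\eta\,d(K).
\end{equation}

\begin{claim}\label{clm:core}
In an optimal clustering, each core lies within one cluster, and different cores lie in different clusters.
\end{claim}
\begin{proof}
Let $a=|A|$, and let $O$ be an optimal cluster maximizing $a_1=|O\cap A|$. Making $A$ a cluster of its own unites at least $a(a-a_1)/2$ separated pairs. So it changes the gain by at least
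\[
\tfrac12a(a-a_1)-2\bar e(A)-e(A,V\setminus A)\ge\tfrac12a(a-a_1)-a^2/10,
\]
using \eqref{eq:core}. By optimality, $a-a_1\le a/5$. Next, \eqref{eq:half} and \eqref{eq:core} give $a_1|O\setminus A|/2\le a_1a/10$, so $|O\setminus A|\le a/5$.

Suppose $v\in A\setminus O$. Removing $v$ from its cluster loses at most $a/5+a/10$. Adding it to $O$ gains at least $4a/5-2\cdot a/10-a/5=2a/5$. This contradicts optimality, so $A\subseteq O$. Since $A$ is a strict majority of $O$, and the same holds for every core in its own cluster, $O$ contains no other core.
\end{proof}

\emph{Sizes.} Every $K\in\cC$ satisfies $|K\cap F|\,|K|\le d(K)/\eta$. Let $\Pi$ be the set of pairs that meet $F$ and lie in a common cluster of $\cC$. Since $\sum_Kd(K)=2k$, both $|F|$ and $|\Pi|$ are at most $2k/\eta$. Also $e(F)\le k+k/\eta$, and $g(F)\le42k$ by \eqref{eq:core}. So $m_0=e(F)+g(F)\le2k/\eta$.

\emph{Cost.} Let $c=|E|-\sum_A\gain(A)-m_0$. The clustering into cores and singletons cuts every edge that meets $F$, and there are at least $m_0$ such edges. Thus $c\ge0$. For $R\subseteq F$,
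\[
\gain(A\cup R)=\gain(A)+\gain(R)+\sum_{v\in R}\bigl(2|N(v)\cap A|-|A|\bigr).
\]
The set $R$ that joins a core in $\cC'$ satisfies the hypothesis of \eqref{eq:joiners}. Therefore
\[
\cost(\cC')\le c+\loss(Y,\cP)+2000\eta k .
\]
By Claim~\ref{clm:core}, an optimal clustering also defines a plan, whose set $Y$ consists of the vertices of $F$ that are clustered with a core. By \eqref{eq:half}, inequality \eqref{eq:joiners} applies here too, and so $\OPT(G)\ge c+\loss^*-2000\eta k$. Since $c\ge0$ and $1\le\alpha\le2$,
\[
\cost(\cC')\le\alpha(c+\loss^*)+\eta^2m_0+2000\eta k\le\alpha\,\OPT(G)+6002\eta k .
\]

\emph{Time.} Scanning $D$ gives $d$, the solid clusters, and their vertices outside the cores. We list the other clusters in full. Scanning the cluster of each $v\in F$ gives $\Pi$. The edges meeting $F$ are the pairs of $\Pi\sym D$ that meet $F$, and from them we obtain $G[F]$ and $g$. All of this, and Lemma~\ref{lem:plan}, takes $O_\eta(k)$ time.

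To form $\cC'$, we detach the vertices of $F$ and reinsert them, while cores keep their labels. Let $\Pi'$ be the analogue of $\Pi$ for $\cC'$. Then $D'=D\sym\Pi\sym\Pi'$. In particular $|\Pi'|\le|\Pi|+|D|+|D'|=O_\eta(k)$, where we used the cost bound and $\OPT(G)\le k$. So $\Pi'$ and $D'$ can be listed in $O_\eta(k)$ time.
\end{proof}

\begin{lemma}[Rebuilding]\label{lem:rebuild}
In $O_\eps(1+|D|)$ time we can turn any $(\cC,D)$, in place, into an $(\alpha+\eps)$-approximate clustering together with its list of disagreements.
\end{lemma}
\begin{proof}
Repeat Algorithm~\ref{alg:improve} until the cost is zero, or until a run takes the cost from $k$ to some $k'\ge k/2$. The running times decrease geometrically. In the second case $k'\le\alpha\,\OPT(G)+12004\eta k'$. This gives the claim when $\eta$ is a sufficiently small multiple of $\eps$.
\end{proof}

We can now state the dynamic algorithm. It follows the background rebuilding scheme of \cite{CCL+26}. Let $G_t$ be the graph after $t$ updates.

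\begin{Algorithm}\label{alg:main}
\textbf{Maintaining an $(\alpha+\eps)$-approximate clustering.}\\
Keep a queue of updates and two copies of the clustering, one \emph{public} and one \emph{hidden}. Queries use the public copy. Both start as the singleton clustering $\cC_0$. Set $\mu=\eps/200$, $D_0=\emptyset$, $t_0=0$ and $\ell_0=1$.

Phase $j\ge1$ begins with update $t_j=t_{j-1}+\ell_{j-1}$ and lasts for $\ell_j=1+\lfloor\mu|D_{j-1}|\rfloor$ updates. The following job is spread evenly over these updates.
\begin{enumerate}[label=(\Roman*)]
\item Concatenate $D_{j-1}$ with the updates $t_{j-1}+1,\dots,t_j$, and keep the pairs that occur an odd number of times. These are the disagreements of $\cC_{j-1}$ in $G_{t_j}$.
\item Apply Lemma~\ref{lem:rebuild}, with accuracy $\eps/2$, to the hidden copy and this list. Record all changes to the copy, and call the result $(\cC_j,D_j)$.
\item Exchange the roles of the two copies, and replay the changes on the copy that is now hidden.
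\end{enumerate}
\end{Algorithm}

\subsection{The Analysis}\label{sec:analysis}
Write $k_j=|D_j|$ and $o_j=\OPT(G_{t_j})$. Lemma~\ref{lem:rebuild} gives $o_j\le k_j\le(\alpha+\eps/2)o_j\le3o_j$. One flip changes the cost of any clustering, and hence $\OPT$, by at most one. We first show that phases are short.

\begin{lemma}\label{lem:phase}
For all $j\ge0$, $\ell_j-1\le6\mu o_j$. If $\ell_j>1$, then also $\ell_{j-1}+\ell_j-1\le12\mu o_{j-1}$.
\end{lemma}
\begin{proof}
We use induction on $j$. There is nothing to prove if $\ell_j=1$. Otherwise $1\le\ell_j-1\le3\mu o_{j-1}$. By the induction hypothesis, $\ell_{j-1}\le1+6\mu o_{j-1}\le9\mu o_{j-1}$. Adding these bounds gives the second statement. Moreover $o_j\ge o_{j-1}-\ell_{j-1}\ge o_{j-1}/2$, which gives the first.
\end{proof}

\subsubsection*{Update Time Analysis}
\begin{lemma}\label{lem:time}
Algorithm~\ref{alg:main} takes $O_\eps(1)$ worst-case time per update.
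\end{lemma}
\begin{proof}
The job of phase $j$ takes $O_\eps(k_{j-1}+\ell_{j-1})$ steps. By Lemma~\ref{lem:phase}, $\ell_{j-1}\le1+k_{j-1}$. By definition, $k_{j-1}\le\ell_j/\mu$. So the job takes $O_\eps(\ell_j)$ steps, and a fixed number of steps per update completes it within the phase.
\end{proof}

\subsubsection*{Approximation analysis}
\begin{lemma}\label{lem:approx}
After every update $t$, the public clustering has cost at most $(\alpha+\eps)\OPT(G_t)$.
\end{lemma}
\begin{proof}
Let $t$ belong to phase $j$. The public clustering is $\cC_i$ with $i\in\{j-1,j\}$, and $i=j-1$ is possible only if $\ell_j>1$. In both cases Lemma~\ref{lem:phase} gives $t-t_i\le12\mu o_i$. So the current cost of $\cC_i$ is at most $(\alpha+\eps/2+12\mu)o_i$, while $\OPT(G_t)\ge(1-12\mu)o_i$. For $\mu=\eps/200$, we have $\alpha+\eps/2+12\mu\le(\alpha+\eps)(1-12\mu)$.
\end{proof}

\paragraph{Proof of Theorems~\ref{thm:main} and~\ref{thm:static}.} By Proposition~\ref{prop:GS}, we may take $\alpha=1.3865$. Theorem~\ref{thm:main} follows from Lemmas~\ref{lem:time} and~\ref{lem:approx}, since the public copy stores labels and member lists explicitly. For Theorem~\ref{thm:static}, apply Lemma~\ref{lem:rebuild} to the singleton clustering with $D=E$. \qed

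\begin{thebibliography}{BCCGM24}\small
\bibitem[ACN08]{ACN08} N. Ailon, M. Charikar, and A. Newman. Aggregating inconsistent information: ranking and clustering. \emph{J. ACM}, 2008.
\bibitem[Bak94]{Bak94} B. Baker. Approximation algorithms for NP-complete problems on planar graphs. \emph{J. ACM}, 1994.
\bibitem[BBC04]{BBC04} N. Bansal, A. Blum, and S. Chawla. Correlation clustering. \emph{Machine Learning}, 2004.
\bibitem[BCCGM24]{BCCGM24} S. Behnezhad, M. Charikar, V. Cohen-Addad, A. Ghafari, and W. Ma. Correlation clustering beyond the pivot algorithm. arXiv:2404.06797.
\bibitem[BDF+26]{BDF+26} V. Braverman, P. Dharangutte, C. Fan, C. Wang, S. Xie, and S. Zhou. Fully dynamic correlation clustering with vertex updates in polylogarithmic update time. arXiv:2611.10184.
\bibitem[BDHSS19]{BDHSS19} S. Behnezhad, M. Derakhshan, M. Hajiaghayi, C. Stein, and M. Sudan. Fully dynamic maximal independent set with polylogarithmic update time. FOCS 2019.
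\bibitem[BDPSW25]{BDPSW25} V. Braverman, P. Dharangutte, S. Pai, V. Shah, and C. Wang. Fully dynamic adversarially robust correlation clustering in polylogarithmic update time. AISTATS 2025. arXiv:2411.09979.
\bibitem[CCL+24]{CCL+24} N. Cao, V. Cohen-Addad, E. Lee, S. Li, A. Newman, and L. Vogl. Understanding the cluster LP for correlation clustering. STOC 2024. Corrected version: arXiv:2404.17509.
\bibitem[CCL+25]{CCL+25} N. Cao, V. Cohen-Addad, E. Lee, S. Li, D. R. Lolck, A. Newman, M. Thorup, L. Vogl, S. Yan, and H. Zhang. Solving the correlation cluster LP in sublinear time. STOC 2025.
\bibitem[CCL+26]{CCL+26} N. Cao, V. Cohen-Addad, E. Lee, S. Li, D. R. Lolck, A. Newman, M. Thorup, L. Vogl, S. Yan, and H. Zhang. Static to dynamic correlation clustering. ICALP 2026. arXiv:2504.12060.
\bibitem[CLLN23]{CLLN23} V. Cohen-Addad, E. Lee, S. Li, and A. Newman. Handling correlated rounding error via preclustering: a 1.73-approximation for correlation clustering. FOCS 2023.
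\bibitem[CLMP24]{CLMP24} V. Cohen-Addad, S. Lattanzi, A. Maggiori, and N. Parotsidis. Dynamic correlation clustering in sublinear update time. ICML 2024.
\bibitem[CM96]{CM96} B. Chazelle and J. Matou\v{s}ek. On linear-time deterministic algorithms for optimization problems in fixed dimension. \emph{J. Algorithms}, 1996.
\bibitem[DKM06]{DKM06} P. Drineas, R. Kannan, and M. Mahoney. Fast Monte Carlo algorithms for matrices I: approximating matrix multiplication. \emph{SIAM J. Comput.}, 2006.
\bibitem[DMM24]{DMM24} M. Dalirrooyfard, K. Makarychev, and S. Mitrovi\'c. Pruned pivot: correlation clustering algorithm for dynamic, parallel, and local computation models. ICML 2024.
\bibitem[FK99]{FK99} A. Frieze and R. Kannan. Quick approximation to matrices and applications. \emph{Combinatorica}, 1999.
\bibitem[FKKT25]{FKKT25} N. Fischer, E. Kipouridis, J. Klausen, and M. Thorup. A faster algorithm for constrained correlation clustering. arXiv:2501.03154.
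\bibitem[FLZ19]{FLZ19} J. Fox, L. M. Lov\'asz, and Y. Zhao. A fast new algorithm for weak graph regularity. \emph{Combin. Probab. Comput.}, 2019.
\bibitem[GS26]{GS26} D. Garc\'ia-Soriano and A. Schohn. Approximate dual separation for the cluster LP: a 1.387-approximation for correlation clustering. arXiv:2607.27829.
\bibitem[vZW09]{vZW09} A. van Zuylen and D. Williamson. Deterministic pivoting algorithms for constrained ranking and clustering problems. \emph{Math. Oper. Res.}, 2009.
\bibitem[Zin03]{Zin03} M. Zinkevich. Online convex programming and generalized infinitesimal gradient ascent. ICML 2003.
\end{thebibliography}

\end{document}
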